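\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\bd}{\blacklozenge}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\acc}{\mathsf{acc}}
\newcommand{\rej}{\mathsf{rej}}

\title{Positive Logic with Actions:\\ Kleene Lattices, Epistemic Systems and the Limits of Decidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the positive logic of a quantale of actions that updates a distributive lattice of propositions with adjoint modalities. Our main result concerns the actions alone: the equational theory of Kleene lattices, i.e.\ of Kleene algebras with a meet but without residuals, is undecidable. It is $\Sigma^0_1$-complete, whereas that of $*$-continuous Kleene lattices is $\Pi^0_1$-complete. So the two theories differ, and the second has no recursive axiomatization. Both lower bounds hold also for commutative composition, and already for inequalities $x^*\le t$ with $x$ a lattice term and $t$ a regular expression. For the logic without iteration we give a cut-free nested sequent calculus, covering all residuals and the assumptions of scenarios such as the muddy children puzzle, and prove the finite model property. This yields the decision procedure for distributive epistemic systems that Sadrzadeh and Dyckhoff anticipated. Adding negation destroys decidability, even without iteration.
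\end{abstract}

\section{Introduction}

Actions, such as programs, messages or announcements, can be performed in sequence, chosen between and repeated. A natural algebra for them is a quantale, i.e.\ a complete lattice with a monoid operation that preserves joins. In the \emph{epistemic systems} of Baltag, Coecke and Sadrzadeh~\cite{BCS}, a quantale of actions updates a lattice of propositions, and each agent has a pair of adjoint modalities on both. Sadrzadeh and Dyckhoff~\cite{SD} gave a cut-free calculus for the propositional half of this structure. The first of their future directions was to add the actions, and so to obtain a decision procedure for a negation-free dynamic epistemic logic.

How much of the logic of a quantale can be decided? With composition, choice and iteration alone one has Kleene algebra, whose equational theory is decidable and is axiomatized by induction rules~\cite{Kozen}. Adding meet and residuals gives action lattices~\cite{KozenAct}. Their theory is undecidable, whether iteration is the join of the powers (Buszkowski~\cite{Busz}) or is given by induction (Kuznetsov~\cite{Kuz,KuzComm}); the proofs store a grammar or a machine in the residuals. Between the two lie \emph{Kleene lattices}, which have meet but no residuals. All their operations are monotone, so theirs is the positive logic of iterated actions. Decision procedures are known for relational models, where meet distributes over join~\cite{BP,Nak}. For Kleene lattices in general, decidability has to our knowledge remained open (see~\cite{DP,Kuz}). So has the question whether the induction rules prove every equation that holds when iteration is a join.

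In this paper we answer both questions negatively. We show that \emph{every class of Kleene lattices that contains the finite commutative ones has an undecidable equational theory}. The theory of all Kleene lattices is $\Sigma^0_1$-complete, and that of the $*$-continuous ones is $\Pi^0_1$-complete. These results are in Section~\ref{sec:kleene}, which uses nothing from earlier sections except the standard Lemma~\ref{closure}.

The closest earlier result is that of Doumane, Kuperberg, Pous and Pradic~\cite{DKPP}: Kleene algebra is undecidable in the presence of hypotheses that bound a letter by a sum of letters. We also work with inequalities of that shape. Our observation is that, when they are \emph{acyclic}, meets can build them into the terms, so that no hypotheses remain. Acyclicity allows each letter to change only boundedly often; we therefore simulate a counter machine with disposable tokens, supplied by an iteration. The use of one branch of a disjunction to check a step goes back to Lincoln et al.~\cite{LMSS}. The use of two inseparable sets of machines to handle the induction rules follows Kuznetsov~\cite{Kuz}.

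From the proof-theoretic side, we show that the proposal of~\cite{SD} succeeds when iteration is left out. We combine their nested sequents with Moortgat's rules for modalities~\cite{Moortgat}, and prove completeness, admissibility of \emph{Cut}, the finite model property and decidability. The method is that of Okada and Terui~\cite{OT}, as adapted to distributive logics by Kozak~\cite{Kozak} and by Galatos and Jipsen~\cite{GJ}. The additional difficulty is that the laws of epistemic systems duplicate modalities and create them from the unit.

On the side of applications, the decision procedure accepts the assumptions used in~\cite{BCS,SD} to reason about honest and dishonest agents. Dyckhoff, Sadrzadeh and Truffaut~\cite{DST} developed a cut-free calculus for a related logic with intuitionistic implication, as a basis for proof search. We show that with implication, or just negation, no decision procedure exists.

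\section{Sequent calculus for positive logic with actions}

\subsection{Sequent Calculus}

\emph{Formulae} have two sorts, \emph{actions} $q$ and \emph{propositions} $m$. They are built from action atoms $\sigma$, propositional atoms $p$ and agents $A$:
\begin{align*}
q &::= \sigma\mid\bot\mid\top\mid q\wedge q\mid q\vee q\mid \bd_A q\mid\Box_A q\mid 1\mid q\bullet q\mid q\backslash q\mid q/q\mid\{m\}m\\
m &::= p\mid\bot\mid\top\mid m\wedge m\mid m\vee m\mid\bd_A m\mid\Box_A m\mid m\cdot q\mid [q]m
\end{align*}
We use $x,y,z$ for formulae of either sort, $\circ$ for either of the products $\bullet$ and $\cdot$, and $\backslash$ and $/$ for the residuals of $\circ$. Thus $m\backslash m'$ is $\{m\}m'$, and $m/q$ is $[q]m$. All expressions are assumed to be well-sorted.

A \emph{scenario} is a finite set of \emph{assumptions} of the forms
\[
x\vdash y_1\vee\dots\vee y_k,\qquad \bd_Ax\vdash y_1\vee\dots\vee y_k,\qquad p\cdot\top\vdash p,\qquad m\cdot\sigma\vdash\bot .
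\]
Here $x,y_1,\dots,y_k$ are atoms of one sort, $k\ge0$, and $m$ is a proposition containing no action, called a \emph{kernel}. We fix a scenario, which may be empty.

An \emph{action context} $\Theta$ is a finite sequence of \emph{action items}, each an action or of the form $\Theta^A$. The empty sequence is $\epsilon$, and concatenation is written with a semicolon. A \emph{propositional context} $\Gamma$ is a non-empty finite set of \emph{propositional items}, each a proposition, or $\Gamma^A$, or $(\Gamma;\theta)$ for an action item $\theta$. An item is identified with the context that contains only it. We put $\Gamma;\epsilon=\Gamma$ and $\Gamma;(\Theta;\theta)=((\Gamma;\Theta);\theta)$, so that the semicolon is associative with unit $\epsilon$. The letter $\Lambda$ ranges over contexts of either sort.

A \emph{context-with-a-hole} $\Delta$ is a composite, possibly empty, of maps of the forms
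\[
\Lambda\mapsto\Lambda;\Lambda',\qquad \Lambda\mapsto\Lambda';\Lambda,\qquad\Lambda\mapsto\Lambda^A,\qquad\Gamma\mapsto\Gamma\cup\Gamma'.
\]
Its value at $\Lambda$ is written $\Delta[\Lambda]$. A \emph{sequent} is $\Lambda\vdash x$, with both sides of the same sort.

The initial sequents are $x\vdash x$ for atoms $x$, together with $\Lambda\vdash\top$ and $\epsilon\vdash1$. The right rules are:
\[
\boxed{\begin{array}{ccc}
\dfrac{\Lambda\vdash x\quad\Lambda\vdash y}{\Lambda\vdash x\wedge y}\,\wedge R&
\dfrac{\Lambda\vdash x_i}{\Lambda\vdash x_1\vee x_2}\,\vee R&
\dfrac{\Lambda\vdash x\quad\Lambda'\vdash y}{\Lambda;\Lambda'\vdash x\circ y}\,\circ R\\[3ex]
\dfrac{x;\Lambda\vdash y}{\Lambda\vdash x\backslash y}\,\backslash R&
\dfrac{\Lambda;x\vdash y}{\Lambda\vdash y/x}\,/R&
\dfrac{\Lambda^A\vdash x}{\Lambda\vdash\Box_Ax}\,\Box R\\[3ex]
\dfrac{\Lambda\vdash x}{\Lambda^A\vdash\bd_Ax}\,\bd R&
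\dfrac{\epsilon\vdash q}{\epsilon\vdash\bd_Aq}\,\bd R_1&
\end{array}}
\]
The left rules are given by \emph{steps} $\Lambda\lhd\Lambda_1\mid\dots\mid\Lambda_k$, with $k\ge0$, some of which carry a \emph{side premiss}. For each step and each $\Delta$, we may infer $\Delta[\Lambda]\vdash z$ from the side premiss, if any, and all of $\Delta[\Lambda_1]\vdash z,\dots,\Delta[\Lambda_k]\vdash z$. A dash indicates $k=0$.
\[
\boxed{\begin{array}{lrcll}
\bot L&\bot&\lhd&-\\
\vee L&x\vee y&\lhd&x\mid y\\
\wedge L&x_1\wedge x_2&\lhd&x_i&i=1,2\\
1L&1&\lhd&\epsilon\\
\circ L&x\circ y&\lhd&x;y\\
\backslash L&\Lambda;(x\backslash y)&\lhd&y&\text{side premiss }\Lambda\vdash x\\
/L&(y/x);\Lambda&\lhd&y&\text{side premiss }\Lambda\vdash x\\
\bd L&\bd_Ax&\lhd&x^A\\
\Box L&(\Box_Ax)^A&\lhd&x\\
K&(\Lambda;\Lambda')^A&\lhd&\Lambda^A;\Lambda'^A&\Lambda\ne\epsilon,\ \Lambda'\ne\epsilon\\
Wk&\Gamma\cup\Gamma'&\lhd&\Gamma
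\end{array}}
\]
Each assumption of the scenario adds steps, which for the four forms are respectively
\[
x\lhd y_1\mid\dots\mid y_k,\qquad x^A\lhd y_1\mid\dots\mid y_k,\qquad p;\Theta\lhd p,\qquad\Gamma;\sigma\lhd-,
\]
the last with side premiss $\Gamma\vdash m$. Contraction for propositions is implicit, since $\Gamma=\Gamma\cup\Gamma$.

\subsection{Sizes of Sequents}

Constants and propositional atoms have \emph{size} $1$. All action atoms have one fixed positive size, at least that of every kernel; this is not circular, since kernels contain no actions. The size $|x|$ of a compound formula is the sum of the sizes of its arguments, plus $2$ for $\bd_A$ and $\Box_A$ and plus $1$ for the other connectives. The \emph{depth} $\delta(x)$ is the nesting depth of the operators $\bd_A$ and $\Box_A$. For contexts, $|\epsilon|=\delta(\epsilon)=0$ and
\[
\begin{array}{lll}
|\Lambda;\Lambda'|=|\Lambda|+|\Lambda'|,&|\Gamma\cup\Gamma'|=\max(|\Gamma|,|\Gamma'|),&|\Lambda^A|=\max(|\Lambda|,1),\\[.5ex]
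\delta(\Lambda;\Lambda')=\max(\delta\Lambda,\delta\Lambda'),&\delta(\Gamma\cup\Gamma')=\max(\delta\Gamma,\delta\Gamma'),&\delta(\Lambda^A)=\delta(\Lambda)+1.
\end{array}
\]
Every context other than $\epsilon$ has positive size. The size of $\Lambda\vdash x$ is $|\Lambda|+|x|$, and its depth is $\delta(\Lambda)$.

Let $\Phi$ be a finite set of formulae, closed under subformulae, that contains the atoms and kernels of the scenario. Fix a finite set of agents containing those of $\Phi$ and of the scenario, and a number $N$ bounding the sizes of the members of $\Phi$. Consider only contexts and sequents built from these formulae and agents. A sequent is \emph{light} if its size is at most $N$ and the sum of its size and depth is at most $2N$. A context $\Lambda$ is \emph{large} if $|\Lambda|>N$ or $\delta(\Lambda)>2N$.

\begin{lemma}\label{light}
\begin{enumerate}
\item If the conclusion of a rule instance is light, so are its premisses.
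\item If $\Lambda$ is large, then so is $\Delta[\Lambda]$, and $\Lambda\vdash x$ is not light.
\item Only finitely many contexts are not large.
\end{enumerate}
\end{lemma}
\begin{proof}
The size and depth of $\Delta[\Lambda]$ are monotone functions of those of $\Lambda$, and are no smaller than them. This gives (2).

For (1), inspection shows that every step $\Lambda\lhd\Lambda_1\mid\dots\mid\Lambda_k$ has $|\Lambda_i|\le|\Lambda|$ and $\delta(\Lambda_i)\le\delta(\Lambda)$. For $K$ this uses the exclusion of $\epsilon$. A side premiss has size at most $|\Lambda|$ and depth at most $\delta(\Lambda)$; for kernels this uses the size of action atoms. So no left rule increases size or depth when read upwards. The same holds for the right rules, with three exceptions. The rule $\Box R$ raises the depth by $1$, but lowers the size by at least $1$. The rules $\backslash R$ and $/R$ do not raise the size, and can raise the depth only to $\delta(x)\le N$.

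For (3), we show by induction on $n$ that finitely many contexts have $|\Lambda|+\delta(\Lambda)\le n$. An item within this bound is in $\Phi$, or is built from contexts within the bound $n-1$. A context within the bound is a set of such items or a sequence of at most $n$ of them.
\end{proof}

\section{Semantics}

\subsection{Algebraic Semantics}

\begin{definition}[\cite{BCS}]
A \emph{quantale} $Q$ is a complete lattice with a monoid structure $(\bullet,1)$ that preserves all joins in each argument. A \emph{$Q$-module} is a complete lattice $M$ with a map $\cdot:M\times Q\to M$ that preserves all joins in each argument, such that $m\cdot1=m$ and $m\cdot(q\bullet q')=(m\cdot q)\cdot q'$. An \emph{epistemic system} has in addition, for each agent $A$, join-preserving maps $\bd_A$ on $Q$ and on $M$ with
\[
\bd_A(q\bullet q')\le\bd_Aq\bullet\bd_Aq',\qquad\bd_A(m\cdot q)\le\bd_Am\cdot\bd_Aq,\qquad1\le\bd_A1 .
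\]
It is \emph{distributive} if $M$ is a distributive lattice.
\end{definition}

An \emph{interpretation} $\sem-$ assigns elements to the atoms. It extends to formulae, with $\Box_A$ the right adjoint of $\bd_A$ and the residuals the right adjoints of the products. It extends to contexts by reading $\epsilon$ as $1$, the semicolon as $\circ$, union as meet and $(-)^A$ as $\bd_A$. A sequent $\Lambda\vdash x$ is \emph{true} if $\sem\Lambda\le\sem x$. It is \emph{valid} if it is true under every interpretation, in every distributive epistemic system, that makes the assumptions true.

\begin{theorem}[Soundness]
Derivable sequents are valid.
\end{theorem}
\begin{proof}
The initial sequents are true. The right rules preserve truth by monotonicity and adjunction, with $1\le\bd_A1$ for $\bd R_1$. Each step whose side premiss is true satisfies $\sem\Lambda\le\sem{\Lambda_1}\vee\dots\vee\sem{\Lambda_k}$. Each $\Delta$ is interpreted by a map that preserves finite joins, including the empty one; distributivity is used here for $\Gamma\mapsto\Gamma\cup\Gamma'$. So the left rules preserve truth.
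\end{proof}

All our counter-models come from the following standard lemma (cf.~\cite{OT,GJ}).

\begin{lemma}\label{closure}
Let $S_1,S_2,S$ be sets, each with a family of \emph{closed} subsets stable under arbitrary intersections, and write $\cl$ for closure. Let $\star$ send pairs in $S_1\times S_2$ to subsets of $S$, and extend it to subsets by taking unions. Suppose that $\{a:a\star b\subseteq Y\}$ and $\{b:a\star b\subseteq Y\}$ are closed whenever $Y$ is closed and the other argument is fixed. Then
\[
\cl(\cl X_1\star\cl X_2)=\cl(X_1\star X_2).
\]
Hence the operation $\cl(X_1\star X_2)$ on closed sets preserves all joins in each argument, and its residuals are $\{b:X_1\star b\subseteq Y\}$ and $\{a:a\star X_2\subseteq Y\}$. The same holds for unary operations.
\end{lemma}
\begin{proof}
Let $Y=\cl(X_1\star X_2)$. The set $\{a:a\star X_2\subseteq Y\}$ is closed and contains $X_1$, so it contains $\cl X_1$. Repeating the argument on the right gives the equation. The rest follows because joins of closed sets are closures of unions, and $\star$ preserves unions.
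\end{proof}

\subsection{Finite Models}

\begin{theorem}[Completeness]\label{complete}
An underivable sequent is false under some interpretation, in a finite distributive epistemic system, that makes the assumptions true.
\end{theorem}
\begin{proof}
Let $\Lambda_0\vdash x_0$ be underivable. Choose $\Phi$, the agents and $N$ so that it is light. Write $\Lambda\Vdash x$ if $\Lambda\vdash x$ is derivable or is not light. By Lemma~\ref{light}(1), the relation $\Vdash$ is closed under all rules.

Call a set $Y$ of contexts of one sort \emph{closed} if:
\begin{itemize}
\item it contains all large contexts of that sort;
\item it contains $\Delta[\Lambda]$ whenever it contains $\Delta[\Lambda_1],\dots,\Delta[\Lambda_k]$, for a step $\Lambda\lhd\Lambda_1\mid\dots\mid\Lambda_k$ whose side premiss, if any, holds for $\Vdash$.
\end{itemize}
Let $Q$ and $M$ consist of the closed sets of the two sorts. By Lemma~\ref{light}, both are finite, inverse images of closed sets under any $\Delta$ are closed, and $D_x=\{\Lambda:\Lambda\Vdash x\}$ is closed for each $x\in\Phi$.

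\emph{The algebra.} Put $\beta_A(\Lambda)=\{\Lambda^A\}$ for $\Lambda\ne\epsilon$, and $\beta_A(\epsilon)=\{\epsilon^A,\epsilon\}$. If $Y$ is closed, then so is $\{\Lambda:\beta_A(\Lambda)\subseteq Y\}$. Indeed, this is the inverse image of $Y$ under $(-)^A$, possibly with $\epsilon$ removed; and $\epsilon$ is neither large nor of the form $\Delta[\Lambda]$ with $\Lambda$ the left side of a step. So Lemma~\ref{closure} applies to the operations
\[
X\circ Y=\cl(X;Y),\qquad\bd_AX=\cl(\beta_AX).
\]
With unit $\cl\{\epsilon\}$, the set $Q$ is a quantale and $M$ is a $Q$-module, since the semicolon is associative with unit $\epsilon$.

We have $1\le\bd_A1$ because $\epsilon\in\beta_A(\epsilon)$. The law $\bd_A(X\circ Y)\le\bd_AX\circ\bd_AY$ follows from
\[
\beta_A(\Lambda;\Lambda')\subseteq\cl(\beta_A\Lambda;\beta_A\Lambda').
\]
This inclusion holds by $K$ if neither context is $\epsilon$, and by $\epsilon\in\beta_A(\epsilon)$ otherwise. For agents outside the chosen set, take $\bd_A$ to be the identity.

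For $X,Y\in M$ we have $X\cap Y=\cl\{\Gamma\cup\Gamma':\Gamma\in X,\ \Gamma'\in Y\}$, by $Wk$ and $\Gamma=\Gamma\cup\Gamma$. So meet preserves joins by Lemma~\ref{closure}, and $M$ is distributive.

\emph{The interpretation.} Interpret each atom $x\in\Phi$ by $\cl\{x\}$. We show by induction that
\begin{equation}\label{truth}
x\in\sem x\subseteq D_x\qquad\text{for all }x\in\Phi .
\end{equation}
For atoms, constants, $\wedge$, $\vee$ and $\circ$, membership is immediate or follows from the left rule. The inclusion follows from the initial sequent or right rule, if there is one, and the fact that $D_x$ is closed. The other cases are as follows.
\begin{itemize}
\item $x\backslash y$. If $\Lambda\in\sem x$, then $\Lambda\Vdash x$, so $\Lambda;(x\backslash y)\in\sem y$ by $\backslash L$ and $y\in\sem y$. Hence $x\backslash y\in\sem{x\backslash y}$. If $\Lambda\in\sem{x\backslash y}$, then $x;\Lambda\in\sem y\subseteq D_y$, and $\backslash R$ applies. The case of $y/x$ is symmetric.
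\item $\bd_Ax$. Membership follows from $x^A\in\beta_A\sem x$ by $\bd L$. The rules $\bd R$ and $\bd R_1$ give $\beta_A\sem x\subseteq D_{\bd_Ax}$.
\item $\Box_Ax$. By $\Box L$, the only element $(\Box_Ax)^A$ of $\beta_A(\Box_Ax)$ is in $\sem x$, which gives membership. If $\Lambda\in\sem{\Box_Ax}$, then $\Lambda^A\in D_x$, and $\Box R$ applies.
\end{itemize}

Each assumption is true by its own steps and Lemma~\ref{closure}; for a kernel $m$, the side premiss is supplied by $\sem m\subseteq D_m$. From \eqref{truth} we obtain $\Lambda\in\sem\Lambda$ for all contexts, by induction, using $Wk$ for unions. If $\Lambda_0\vdash x_0$ were true, we would have $\Lambda_0\in\sem{x_0}\subseteq D_{x_0}$. This is impossible, since that sequent is light and underivable.
\end{proof}

\begin{corollary}\label{decidable}
Validity in distributive epistemic systems, relative to a given scenario, is decidable and has the finite model property. The rule \emph{Cut}, from $\Lambda\vdash x$ and $\Delta[x]\vdash y$ to $\Delta[\Lambda]\vdash y$, is admissible.
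\end{corollary}
\begin{proof}
Search in parallel for a derivation and for a finite counter-model; exactly one exists. \emph{Cut} preserves validity, which coincides with derivability.
\end{proof}

\section{Iteration and Kleene Lattices}\label{sec:kleene}

We now add iteration, and drop the propositions, modalities and residuals.

\begin{definition}
A \emph{Kleene lattice} is a lattice with a least element $\bot$, a monoid structure $(\bullet,1)$ that preserves finite joins (including $\bot$) in each argument, and an operation $(-)^*$ such that
\[
\begin{array}{ll}
1\vee(x\bullet x^*)\le x^*,\qquad&x\bullet y\le y\ \text{ implies }\ x^*\bullet y\le y,\\
1\vee(x^*\bullet x)\le x^*,&y\bullet x\le y\ \text{ implies }\ y\bullet x^*\le y .
\end{array}
\]
It is \emph{$*$-continuous} if $x\bullet y^*\bullet z$ is always the join of the elements $x\bullet y^n\bullet z$.
\end{definition}

Every quantale is a $*$-continuous Kleene lattice, with $x^*=\bigvee_nx^n$. We use two standard facts about Kleene algebras~\cite{Kozen}: the element $x^*$ is the least $z$ with $1\vee x\vee(z\bullet z)\le z$, and
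\begin{equation}\label{unfold}
x^*=1\vee x\vee\dots\vee x^{n-1}\vee(x^n\bullet x^*).
\end{equation}

\subsection{Machines and Moves}

A \emph{machine} has two counters, a finite set $S$ of states including $s_0$, $\acc$ and $\rej$, and transitions $s\to s'$ labelled $\mathsf{skip}$, $\mathsf{inc}_i$, $\mathsf{dec}_i$ or $\mathsf{zero}_i$, for $i=1,2$. The states $\acc$ and $\rej$ have no outgoing transition. Every other state has either one, labelled $\mathsf{skip}$ or $\mathsf{inc}_i$, or two, labelled $\mathsf{dec}_i$ and $\mathsf{zero}_i$ for the same $i$. The last two are enabled when counter $i$ is positive and zero respectively. Started in $s_0$ with both counters zero, the machine accepts, rejects or runs forever. From any program with these three possible outcomes one can compute a machine with the same outcome~\cite{Minsky}.

By inserting two $\mathsf{skip}$ transitions, through new states, after each transition, we may assume:
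\begin{itemize}
\item[(M1)] there are no transitions $s\to s'$ and $s'\to s$ together, and in particular no loops;
\item[(M2)] no state is both the target of a decrement and the source of an increment.
\end{itemize}

The set of \emph{tokens} is $T=S\cup\{f,c_1,c_2,d\}$. Here $f$ is a fresh token, $c_i$ is a unit of counter $i$, and $d$ is a discarded token. For a set $K$ of letters, let $K^\oplus$ be the set of \emph{commutative} words over $K$, with empty word $\epsilon$. Put
\[
K_0=\{f,c_1,c_2,d\},\qquad K_1=K_0\setminus\{c_1\},\qquad K_2=K_0\setminus\{c_2\},\qquad K_3=\{f\}.
\]
A \emph{move} is a quadruple $\mu=(a,b,v,j)$ with $a,b\in T$, $v\in S\cup\{\epsilon\}$ and $0\le j\le3$. It rewrites a whole word $avu$ to $bvu$, provided that $u\in K_j^\oplus$. The moves of a machine are the \emph{starting move} $(f,s_0,\epsilon,3)$ and two moves for each transition $s\to s'$:
\[
\boxed{\begin{array}{l|ll}
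\text{label}&\text{entering move}&\text{leaving move}\\\hline
\mathsf{skip}&(f,s',s,0)&(s,d,s',0)\\
\mathsf{inc}_i&(f,s',s,0)&(s,c_i,s',0)\\
\mathsf{dec}_i&(c_i,s',s,0)&(s,d,s',0)\\
\mathsf{zero}_i&(f,s',s,i)&(s,d,s',0)
\end{array}}
\]
Give \emph{rank} $4$ to $f$, rank $2$ to $c_1$ and $c_2$, and rank $0$ to $d$. Give rank $1$ to the targets of decrements and rank $3$ to the other states. By (M2), in every move the rank of $b$ is less than that of $a$.

A word is \emph{accepting} if it is $\acc\,u$ with $u\in K_0^\oplus$. It is \emph{exhausted} if it lies in $(T\setminus\{f\})^\oplus$. A word \emph{reaches} the words obtained from it by zero or more moves.

\begin{lemma}\label{simulate}
\begin{enumerate}
\item The machine accepts iff some $f^n$ reaches an accepting word.
\item The machine does not reject iff every $f^n$ reaches a word that is accepting or exhausted.
\end{enumerate}
\end{lemma}
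\begin{proof}
Say that $s\,c_1^{n_1}c_2^{n_2}u$, with $u\in\{f,d\}^\oplus$, \emph{codes} the configuration $(s,n_1,n_2)$. The empty word is exhausted and admits no move. For $n\ge1$, only the starting move applies to $f^n$, and it gives a code of the initial configuration.

A code contains exactly one state $s$, so only the entering move of a transition out of $s$ can apply to it. The entering move for $\mathsf{dec}_i$ needs a token $c_i$, and that for $\mathsf{zero}_i$ needs there to be none. So only the move for the enabled transition $s\to s'$ can apply, and it does apply if the code contains $f$. The result contains exactly the two states $s$ and $s'$. To such a word only leaving moves can apply, and by (M1) the token that changes is $s$. The result is unique and codes the next configuration.

Thus the words reached from $f^n$ form a single sequence, which is finite since ranks decrease, and which follows the run of the machine. It ends at an exhausted word or at a code of a halting configuration. An accepting word can occur in it only as a code of an accepting configuration. Each transition uses at most one $f$. So, if the run halts after $k$ transitions and $n\ge k+2$, the sequence ends at a code of the halting configuration and all its words contain $f$. Both claims follow.
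\end{proof}

\subsection{Encoding}

We use each token and each move as a variable. For each token $a$, define a lattice term by recursion on rank:
\[
x_a\ =\ a\wedge\bigwedge_{\mu=(a,b,v,j)}(\mu\vee x_b),
\]
where $\mu$ ranges over the moves with first component $a$. With $z_0,\dots,z_3$ as parameters, and reading an empty $v$ as $1$, put
\[
t_0\ =\ (z_0\bullet\acc\bullet z_0)\ \vee\bigvee_{\mu=(a,b,v,j)}\big((z_j\bullet\mu\bullet z_j\bullet v\bullet z_j)\vee(z_j\bullet v\bullet z_j\bullet\mu\bullet z_j)\big).
\]
Informally, a proof makes a move by weakening $x_a$ to $\mu\vee x_b$. In the first branch, $t_0$ checks that the move was legal. In the second, the computation continues.

\begin{lemma}\label{won}
In a Kleene lattice, assign elements to the tokens, moves and parameters so that $1\le z_j$, $z_j\bullet z_j\le z_j$, and $a\le z_j$ for $a\in K_j$. Let $e$ be below every $z_j$, and let $r\ge t_0$. Call a word over $T$ \emph{won} if
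\[
x_{a_1}\bullet\dots\bullet x_{a_n}\bullet e\le r
\]
for every ordering $a_1,\dots,a_n$ of it. Then accepting words are won, and so is every word that reaches a won word.
\end{lemma}
\begin{proof}
We have $x_a\le a$ for all $a$. So any product, possibly empty, of $e$ and of elements $x_a$ with $a\in K_j$ is below $z_j$. For an accepting word, the displayed product is therefore below $z_0\bullet\acc\bullet z_0$.

Suppose that $\mu=(a,b,v,j)$ rewrites $avu$ to a won word $bvu$. In the product for an ordering of $avu$, replace the factor $x_a$ by the larger element $\mu\vee x_b$, and distribute. The product containing $x_b$ is below $r$, because $bvu$ is won. In the product containing $\mu$, all other factors are below $z_j$, except for one factor $x_v\le v$ if $v\ne\epsilon$. So that product is below one of the two terms for $\mu$ in $t_0$. Hence $avu$ is won, and the claim follows by induction on the number of moves.
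\end{proof}

\subsection{Counter-models}

Let $P$ be the monoid of commutative words over the tokens and the moves. Call $Y\subseteq P$ \emph{closed} if, for every move $\mu=(a,b,v,j)$ and every $u\in P$,
\[
\mu u\in Y\ \text{ and }\ bu\in Y\quad\text{imply}\quad au\in Y .
\]
For $n\in\mathbb N\cup\{\infty\}$, let $Q_n$ be the family of closed sets that contain all words of length greater than $n$. It is stable under intersections, and with $Y$ it contains $\{u:uu'\in Y\}$ for each $u'\in P$. Write $\cl$ for closure with respect to $Q_n$.

By Lemma~\ref{closure}, $Q_n$ is a commutative quantale with product $\cl(XY)$ and unit $\cl\{\epsilon\}$. Its meets are intersections, and $\cl$ carries unions and products of subsets of $P$ to joins and products in $Q_n$. If $n$ is finite, so is $Q_n$. Interpret each token or move $\ell$ by $\cl\{\ell\}$, and $z_j$ by $\cl(K_j^\oplus)$.

\begin{lemma}\label{model}
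Let $F\subseteq T^\oplus$ contain the accepting words. Let $W$ consist of:
\begin{itemize}
\item[(a)] the words over $T$ that reach a word of $F$;
\item[(b)] the words $\mu vu$, for $\mu=(a,b,v,j)$ a move and $u\in K_j^\oplus$;
\item[(c)] the words of length greater than $n$.
\end{itemize}
Then $W\in Q_n$ and $\sem{t_0}\subseteq W$. Moreover, $a\in\sem{x_a}$ for every token $a$.
\end{lemma}
\begin{proof}
Let $\mu=(a,b,v,j)$, and suppose that $\mu u,bu\in W$. These words have the same length as $au$, so we may assume that this length is at most $n$. Then $\mu u$ is of kind (b). Words of kind (b) contain exactly one move, so $u=vu'$ with $u'\in K_j^\oplus$. Hence $\mu$ rewrites $au$ to $bu$. The word $bu$ contains no move, so it is of kind (a), and therefore so is $au$. Thus $W\in Q_n$.

The term $t_0$ has no meets. So $\sem{t_0}$ is the closure of the set of accepting words and words of kind (b), and is contained in $W$.

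The last claim is by induction on rank. Clearly $a\in\cl\{a\}$. For a move $\mu=(a,b,v,j)$, the closed set $\sem{\mu\vee x_b}$ contains $\mu$ and, by the induction hypothesis, $b$. So it contains $a$.
\end{proof}

\subsection{Undecidability Theorem}

For a machine $\mathcal M$, take $z_j=(\bigvee K_j)^*$ and $t=t_0\vee(\bigvee(T\setminus\{f\}))^*$. Let $E_{\mathcal M}$ be the inequality
\[
x_f^{\,*}\le t .
\]
It is computable from $\mathcal M$. The term $x_f$ uses only $\wedge$ and $\vee$, and $t$ is a regular expression without nested iteration.

\begin{theorem}\label{main}
\begin{enumerate}
\item If $\mathcal M$ accepts, then $E_{\mathcal M}$ holds in every Kleene lattice.
\item If $\mathcal M$ does not reject, then $E_{\mathcal M}$ holds in every $*$-continuous Kleene lattice.
\item If $\mathcal M$ rejects, then $E_{\mathcal M}$ fails in a finite commutative quantale.
\end{enumerate}
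\end{theorem}
\begin{proof}
In any Kleene lattice, the chosen $z_j$ satisfy the conditions of Lemma~\ref{won}. Suppose that $\mathcal M$ does not reject, and apply that lemma with $e=1$ and $r=t$. Exhausted words are won, by the last disjunct of $t$. So Lemma~\ref{simulate}(2) gives
\begin{equation}\label{powers}
x_f^{\,k}\le t\qquad\text{for all }k\ge0
\end{equation}
in every Kleene lattice. With $*$-continuity, this proves (2).

Suppose that $\mathcal M$ accepts. Since $x_f\le f\le z_j$, we have $x_f^{\,*}\le z_j$ for all $j$. So Lemma~\ref{won} also applies with $e=x_f^{\,*}$ and $r=t$. By Lemma~\ref{simulate}(1), there is an $n$ with $x_f^{\,n}\bullet x_f^{\,*}\le t$. Together with \eqref{powers} and \eqref{unfold}, this proves (1).

Suppose that $\mathcal M$ rejects. Let $F$ be the set of accepting or exhausted words. By Lemma~\ref{simulate}(2), some $f^n$ reaches no word of $F$. Apply Lemma~\ref{model} in $Q_n$, where the value of $(\bigvee K_j)^*$ is $\cl(K_j^\oplus)$, as required. The last disjunct of $t$ denotes the closure of the set of exhausted words, so $\sem t\subseteq W$. But $f^n\in\sem{x_f^{\,*}}$ and $f^n\notin W$. This proves (3).
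\end{proof}

\begin{theorem}\label{classes}
Let $\mathcal K$ be a class of Kleene lattices that contains every finite commutative quantale. Then the equational theory of $\mathcal K$ is undecidable. If it is recursively enumerable, it is $\Sigma^0_1$-complete. If all members of $\mathcal K$ are $*$-continuous, it is $\Pi^0_1$-hard.
\end{theorem}
\begin{proof}
The last claim follows from parts (2) and (3) of Theorem~\ref{main}, since not rejecting is a $\Pi^0_1$-complete property of machines.

Suppose that the theory is recursively enumerable, and let $H$ be any recursively enumerable set. By the recursion theorem we can compute from $k$ a machine $\mathcal M_k$ that behaves as follows. It enumerates $H$ and the theory in parallel, accepts if $k$ appears first, and rejects if $E_{\mathcal M_k}$ appears first. By Theorem~\ref{main}(3), it cannot reject. If $k\in H$, it therefore accepts, and $E_{\mathcal M_k}$ is in the theory by Theorem~\ref{main}(1). If $k\notin H$, then $E_{\mathcal M_k}$ is not in the theory, for otherwise the machine would reject. So $H$ reduces to the theory, which is thus $\Sigma^0_1$-complete. In particular, the theory cannot be decidable.
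\end{proof}

\begin{corollary}
\begin{enumerate}
\item The equational theories of Kleene lattices and of commutative Kleene lattices are $\Sigma^0_1$-complete.
\item The equational theory of $*$-continuous Kleene lattices is $\Pi^0_1$-complete. It has no recursive axiomatization, and neither has that of quantales with iteration.
\item Some equation holds in all $*$-continuous Kleene lattices, hence in all finite ones, but not in all Kleene lattices.
\end{enumerate}
\end{corollary}
\begin{proof}
The classes in (1) are defined by finitely many quasi-equations, so Theorem~\ref{classes} applies. It also gives the lower bounds in (2).

For the upper bound, Palka~\cite{Palka} proved that the equational theory of $*$-continuous action lattices is $\Pi^0_1$ and has a complete cut-free infinitary sequent calculus. A cut-free derivation of a residual-free sequent uses no rule for residuals, and so is sound in every $*$-continuous Kleene lattice. Our theory is therefore the residual-free fragment of hers.

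Part (3) follows since the theory in (2) contains that of all Kleene lattices and is not recursively enumerable.
\end{proof}

\section{Epistemic Applications}

Consider the muddy children puzzle, as formalized in~\cite{BCS}. The atom $s_\beta$ says that exactly the children in $\beta$ are muddy, $D_i$ that child $i$ is muddy, and $D_\emptyset$ that none is. The action $\sigma_0$ is the father's announcement, and $\sigma$ is a round of negative answers. The assumptions used to solve the puzzle are
\[
\begin{array}{lll}
\bd_is_\beta\vdash s_{\beta\setminus\{i\}}\vee s_{\beta\cup\{i\}},\quad&s_\beta\vdash D_i\ \ (i\in\beta),\quad&s_\emptyset\vdash D_\emptyset,\\
D_i\cdot\top\vdash D_i,&\bd_i\sigma_0\vdash\sigma_0,&\bd_i\sigma\vdash\sigma,\\
D_\emptyset\cdot\sigma_0\vdash\bot,&(\bigvee_i\Box_iD_i)\cdot\sigma\vdash\bot .
\end{array}
\]
They form a scenario in our sense. A round $\sigma'$ in which someone lies, unnoticed by child $j$, is described by the further assumption $\bd_j\sigma'\vdash\sigma$, which is also of a permitted form. So Corollary~\ref{decidable} decides every iteration-free positive question about these situations. The change in the children's uncertainty after each announcement, entered by hand in~\cite{SD}, is here derived by the rule $K$.

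Theorem~\ref{classes} shows that the procedure cannot be extended to the whole language with iteration. Nor can it be extended to negation. The reason is that the modalities can imitate the iterations on the right of $E_{\mathcal M}$, while negation supplies the fresh tokens.

\begin{theorem}\label{negation}
Let there be at least four agents, and add a connective $\neg$ to the propositions. Let $\mathcal K$ be a class of epistemic systems, each with an operation $\neg$ on $M$ such that $m\wedge\neg m=\bot$. Suppose that $\mathcal K$ contains all systems whose module is the two-element Boolean algebra. Then validity in $\mathcal K$ is $\Sigma^0_1$-hard. This holds with no assumptions and no iteration, and without the connectives $q\backslash q'$, $q/q'$ and $\{m\}m'$.
\end{theorem}
\begin{proof}
Given a machine, regard its tokens and moves as action atoms, and take $z_j=1\vee\Box_{A_j}1$ for four distinct agents $A_0,\dots,A_3$. In $x_f$, replace each token $a\in K_0$ by its meet with those $z_j$ for which $a\in K_j$, and call the result $\alpha$. Put $\tau=t_0\wedge z_3$. We claim that the sequent
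\begin{equation}\label{negseq}
[\top]\neg[\alpha]\bot\ \wedge\ [\tau]\bot\ \vdash\ \bot
\end{equation}
is valid in $\mathcal K$ iff the machine accepts.

Suppose that it accepts. In every epistemic system,
\[
\bd_A(\Box_A1\bullet\Box_A1)\le\bd_A\Box_A1\bullet\bd_A\Box_A1\le1,
\]
so $z_j\bullet z_j\le z_j$. Lemma~\ref{won}, with $e=1$ and $r=t_0$, and Lemma~\ref{simulate}(1) give $\alpha^n\le t_0$ for some $n$. Since $\alpha\le z_3$, we have $\alpha^n\le\tau$.

Let $h$ be the value of the left side of \eqref{negseq}. Then $h\cdot\alpha^n=\bot$. If $h\cdot\alpha^{k+1}=\bot$, then $h\cdot\alpha^k\le[\alpha]\bot$. But also $h\cdot\alpha^k\le h\cdot\top\le\neg[\alpha]\bot$, so $h\cdot\alpha^k=\bot$. By downward induction, $h=\bot$.

Suppose that the machine does not accept, and take the quantale $Q_\infty$. Every subset of $T^\oplus$ is closed, since its words contain no moves. In particular $\bot=\emptyset$, $1=\{\epsilon\}$, and each $K_j^\oplus$ is closed. Define
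\[
\bd_{A_j}X=\begin{cases}\bot&\text{if }X=\emptyset,\\1&\text{if }\emptyset\ne X\subseteq K_j^\oplus,\\\top&\text{otherwise.}\end{cases}
\]
This map preserves joins and fixes $1$. It satisfies $\bd_{A_j}(X\bullet Y)\le\bd_{A_j}X\bullet\bd_{A_j}Y$, because $K_j^\oplus$ is a submonoid. Moreover $\Box_{A_j}1=K_j^\oplus$, so the $z_j$ have the values used in Lemma~\ref{model}, and $\sem\alpha=\sem{x_f}$. For other agents, take identity maps.

Apply Lemma~\ref{model} with $F$ the set of accepting words. It gives $f\in\sem\alpha$ and $\sem\tau\subseteq W\cap\{f\}^\oplus$. The last set is empty, by Lemma~\ref{simulate}(1).

Let $M=\{\bot,\top\}$, with every $\bd_A$ the identity. Put $m\cdot X=m$ if $X\ne\emptyset$, and $m\cdot\emptyset=\bot$. This is a module, since a join in $Q_\infty$ is non-empty iff some member is, and a product is non-empty iff both factors are. The law $\bd_A(m\cdot X)\le\bd_Am\cdot\bd_AX$ holds because $\bd_AX$ is non-empty when $X$ is. In this system $[\alpha]\bot=\bot$ and $[\tau]\bot=\top$, so \eqref{negseq} is false.
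\end{proof}

In particular, the logics of epistemic systems over Heyting algebras and over Boolean algebras are undecidable. The first half of the proof uses only finite joins and no law about $\bd_A1$, and the counter-model satisfies $\bd_A1=1$. So the result depends neither on completeness of the lattices nor on the choice of unit law. It therefore covers the intuitionistic logic of~\cite{DST}.

\section{Conclusion and Future Work}

We have shown that meet alone, without residuals, makes the equational theory of Kleene algebra undecidable, and separates the inductive from the $*$-continuous reading of iteration. We have also located the boundary for epistemic systems. Their positive logic over distributive modules is decidable, with all residuals and with scenario assumptions. Adding either iteration or negation makes it undecidable.

Some questions remain:
\begin{itemize}
\item We have not determined the complexity of the decidable logic. The bound on model size given by Lemma~\ref{light} is non-elementary, and we have no matching lower bound.
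\item Our counter-models are not required to be distributive, and distributivity of meet over join would invalidate the encoding's treatment of moves. The proof therefore says nothing about distributive Kleene lattices.
\item The inequalities $E_{\mathcal M}$ use unboundedly many variables, and Theorem~\ref{negation} uses four agents. We do not know the least numbers that suffice.
\end{itemize}

\end{document}
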